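\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\Sm}{\mathcal Sm}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\HI}{\mathrm{HI}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\td}{td}
\title{0-cycles and motives as representations of automorphism groups of fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $F$ be a universal domain over a perfect field $k$, and $G=\mathrm{Aut}(F|k)$. We prove Rovinsky's conjecture that, for any smooth proper variety $X$, the Chow group $CH_0(X_F)_{\Q}$ is the largest homotopy invariant quotient of the representation of $G$ on generic 0-cycles. Hence the homotopy invariant representations of $G$ are exactly the modules over birational Chow motives.

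More generally, Voevodsky's homotopy invariant sheaves with transfers, with rational coefficients, form a Serre subcategory of the smooth representations of $G$. We also disprove a conjecture of Jannsen and Rovinsky on higher extensions.
\end{abstract}
\maketitle

Let $k$ be a perfect field, and $F$ be an algebraically closed extension of $k$ of infinite transcendence degree. For an intermediate field $L$, set $G_L:=\mathrm{Aut}(F|L)$, and set $G:=G_k$. All representations are over $\Q$. A representation $W$ of $G$ is {\sl smooth} if each vector is fixed by $G_L$ for some $L$ finitely generated over $k$. A smooth representation is {\sl stable} (or `homotopy invariant') if $W^{G_L}=W^{G_{L'}}$ for each purely transcendental extension $L'|L$ of intermediate fields. Denote the corresponding categories by $\Sm_G\supset\cI_G$. Stability passes to subobjects and to products in $\Sm_G$, so any smooth $W$ has a largest stable quotient $\cI W$.

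For an irreducible $k$-variety $X$, let $X^{\gen}\subseteq X(F)$ be the set of generic points, i.e., of embeddings $k(X)\hookrightarrow F$ over $k$. The modules $\Q[X^{\gen}]$ of generic 0-cycles generate $\Sm_G$. Set $C_{k(X)}:=\cI\Q[X^{\gen}]$.

Our first result (Theorem~\ref{main}) is that
\[C_{k(X)}=CH_0(X_F)_{\Q}\qquad\text{for any smooth proper irreducible }X.\]
Thus rational equivalence is determined by the $G$-action on the generic points. It follows that $\cI_G$ is the category of modules over the birational Chow motives of \cite{KS}, and that it is a tensor category (Corollary~\ref{structure}). In characteristic 0, the objects of $\cI_G$ are the stable birational invariants with Galois descent of \cite{R3}. Such an invariant is a priori functorial only for dominant maps. The theorem equips it with an action of all Chow correspondences.

Next, let $\HI$ be the category of $\Q$-linear homotopy invariant Nisnevich sheaves with transfers over $k$, i.e., the heart of the homotopy $t$-structure on Voevodsky's category $DM^{\mathrm{eff}}(k,\Q)$. We show (Theorem~\ref{serre}) that $\cF\mapsto\cF(F)$ identifies $\HI$ with a full subcategory of $\Sm_G$ closed under subquotients and extensions. It contains $\cI_G$ and $F^{\times}\otimes\Q$, and $\Q$ is projective in it. Jannsen and Rovinsky asked for an enlargement of $\cI_G$ with these properties, related to effective mixed motives, in the introduction to \cite{JR}.

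They also conjectured that the groups $\Ext^*$ between stable representations are the same in $\cI_G$ and in $\Sm_G$. A counterexample in degree 2 is given in \S\ref{higher}.

Bezrukavnikov and Rovinsky \cite{BR} study 0-cycles on Grassmannians as modules over linear groups, and point out that these arise from representations of $G$. The formula for $C_{k(X)}$ was conjectured in \cite[\S6]{R1}, for $k$ algebraically closed of characteristic 0; see also \cite{R2,R3}. It was known for curves \cite[Corollary~6.21]{R1}, for varieties unirational over a curve, and in some other cases where $CH_0$ is known \cite{R2}. The new step is a criterion valid for all smooth representations (Proposition~\ref{criterion}): an equivariant function of a generic point that satisfies Abel's theorem along curves factors through the group of 0-cycle classes. Its proof uses residual intersections, as Chow's moving lemma does, and then exchanges of transcendence bases. We do not prove the further conjecture of \cite{R2,R3} that irreducible stable representations embed into differential forms.

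\section{Generic functions and generators of $h_0$}\label{generic}

A subfield $K\supseteq k$ of $F$ is {\sl small} if it is algebraically closed and of finite transcendence degree over $k$. Any finite collection of varieties and morphisms over $F$ is defined over a small field. All notions and results below apply with $(K,G_K)$ in place of $(k,G)$. We write $\td(x/K)$ for the transcendence degree of $K(x)$ over $K$. Curves are smooth and connected unless stated otherwise, and $\overline C$ is the smooth completion of a curve $C$.

For a smooth $F$-variety $Y$, let $h_0(Y)$ be the quotient of $\Q[Y(F)]$ by the cycles $\nu_*\dv f$, where $\nu:C\to Y$ is a morphism from a curve and $f\in F(C)^{\times}$ equals 1 on $\overline C\setminus C$. By taking norms, it suffices to use the normalizations of the closed integral one-dimensional subschemes of $Y$. This is the 0-th Suslin homology group of $Y$; it is $CH_0(Y)_{\Q}$ if $Y$ is proper.

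\begin{lemma}\label{moving}
\begin{enumerate}
\item If $Y$ is defined over a small field $K$, then $h_0(Y)$ is spanned by the points generic over $K$.
\item Let $C=\bigcup_iC_i$ be an open cover of a curve. A function on $C(F)$ that factors through $h_0(C_i)$ on each $C_i$ factors through $h_0(C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $x\in Y(F)$ and $d=\dim_xY>0$. Enlarging $K$, assume that $x\in Y(K)$. Take an \'etale $K$-morphism from a neighbourhood of $x$ to $\A^d$ sending $x$ to 0, and a vector $v$ generic over $K$. Let $C$ be the component through $x$ of the preimage of the line $Fv$. We call $C$ a {\sl generic line} through $x$. It is defined over $K':=\overline{K(v)}$, and its points outside $C(K')$ are generic in $Y$ over $K$.

Let $Z$ be an effective divisor of large degree supported outside $\overline C(K')$. By Riemann--Roch, the system of functions $f$ with $\dv f+[x]+Z\ge0$ that equal 1 on $\overline C\setminus C$ has no base points. Its generic member gives a relation $[x]=Z'-Z$, where $Z'$ has no $K'$-points.

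(2) We may assume that $C=C_1\cup C_2$. By weak approximation, a function equal to 1 on $\overline C\setminus C$ is a product $f_1f_2$ with $f_i=1$ on $\overline C\setminus C_i$.
\end{proof}

Let $W\in\Sm_G$, and $U$ be a smooth irreducible $k$-variety. A {\sl generic function} on $U$ is an equivariant map $m:U^{\gen}\to W$. We extend it linearly to generic 0-cycles. As $U^{\gen}\cong G/G_{k(U)}$, it amounts to a vector of $W^{G_{k(U)}}$. Every vector of $W$ is a value of a generic function on some $U$.

We call $m$ {\sl regular} if it extends to a linear map $\mu:h_0(U_F)\to W$. It is enough that $\mu$ agree with $m$ at the points generic over some small field $K$. Indeed, for $\sigma\in G$ the maps $\mu$ and $\sigma\mu\sigma^{-1}$ then agree at the points generic over $K\sigma(K)$. So $\mu$ is equivariant by Lemma~\ref{moving}, and it agrees with $m$ on the whole orbit $U^{\gen}$. By the same lemma, $\mu$ is unique, and its image is spanned by the values of $m$. In particular, to prove regularity we may replace $k$ by $\overline k$ and $U$ by its geometric components.

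A morphism $q:Y\to U_F$ from a smooth irreducible $F$-variety is {\sl $k$-dominant} if its image lies in no proper closed subvariety defined over $k$. Then $mq$ is a generic function on $Y$ over any small field of definition of $q$. By the above, its regularity does not depend on this field. If it is regular, we say that $m$ is {\sl regular along $Y$}, and denote the extension by $\mu_Y:h_0(Y)\to W$. Thus
\begin{equation}\label{value}
\mu_Y(y)=m(qy)\quad\text{if $y$ is generic over some small field of definition of $q$.}
\end{equation}
If $m$ itself is regular, then it is regular along any such $Y$, and $\mu_Y=\mu q_*$.

\section{The one-dimensional case}

The following is due to Rovinsky \cite[Corollary~6.21]{R1} in characteristic 0.

\begin{proposition}\label{curves}
A generic function on a curve with values in a stable representation is regular.
\end{proposition}
\begin{proof}
We may assume that $k=\overline k$ and that the curve $C$ is projective. For $N\gg0$, the map $\mathrm{Sym}^NC\to\Pic^NC$ is a projective bundle. For independent generic points $x_1,\dots,x_N$, the vector $\sum m(x_i)$ is fixed by $G_{k(\mathrm{Sym}^NC)}$, and so by $G_{k(\Pic^NC)}$. This defines generic functions $\varepsilon$ on the varieties $\Pic^NC$, $N\gg0$, with $\varepsilon(\sum x_i)=\sum m(x_i)$.

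It follows that $m(x)=\varepsilon(a+x)-\varepsilon(a)$ if $x$ is generic and $a\in\Pic^NC$ is generic over $k(x)$. Let $Z$ be any effective divisor supported on $C^{\gen}$, and take $a$ generic over its points. Telescoping gives $m(Z)=\varepsilon(a+Z)-\varepsilon(a)$. Hence $m$ kills the principal divisors supported on $C^{\gen}$, and it extends by Lemma~\ref{moving}.
\end{proof}

\section{The two-dimensional case}\label{surfaces}

In this section $k=\overline k$, $Y$ is a smooth projective surface over $k$, $D\subset Y$ is a reduced divisor, possibly empty, and $m$ is a generic function on $U:=Y\setminus D$. Any smooth surface is of this form. A {\sl curve on $Y$} is a smooth connected closed curve in $Y_F$. It is {\sl free} if it is not defined over any small field of transcendence degree $\le2$ over $k$. So a free curve is not defined over $\overline{k(x)}$ for any $x\in Y(F)$.

\subsection{General curves}
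Let $Z\subsetneq Y_F$ be a closed subscheme, and $\mathcal L$ be a sufficiently high twist of a line bundle by $\mathcal O(1)$. Let $s_0$ be a section of $\mathcal L$ with finitely many zeros on $Z$. Assume that at each of these zeros either $Z$ has embedding dimension $\le1$ or $ds_0\neq0$. The affine space $V$ of sections that agree with $s_0$ on $Z$ will be called a {\sl system}.

A {\sl general curve} of $V$ is the zero locus $B_s$ of a section $s\in V$ generic over a small field $K$, over which all previously chosen data are defined. By Bertini's theorem and ampleness, $B_s$ is smooth and connected. It has no $K$-points outside $Z$. It is free, even over $K$, since $\dim V$ is large.

\begin{lemma}\label{residual}
Let $V$ be defined over a small field $k_1\subseteq K$, and $s\in V$ be generic over $K$. Let $C$ be a curve on $Y$ defined over $K$, but not over $k_1$. Then a point $y\in(B_s\cap C)\setminus Z$ is defined neither over $K$ nor over $\overline{k_1(s)}$.
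\end{lemma}
\begin{proof}
We know that $y\notin Y(K)$, so $y$ is generic on $C$ over $K$, and $\td(s/K(y))\ge\dim V-1$. As $C$ is not defined over $k_1$, one has $\td(y/k_1)=2$. If $y$ were algebraic over $k_1(s)$, we would get $\td(s/k_1(y))=\dim V-2$, a contradiction.
\end{proof}

\subsection{A reciprocity law}\label{recipr}
Let $C\not\subset D$ be a curve on $Y$, and $x\in C\cap U$. Choose a general curve $H\in|\mathcal O(n)|$, $n\gg0$. Then choose a general curve $A$ whose equation agrees on $D$ with that of $C+H$. Both are free and avoid $x$. The ratio $\varphi$ of the two equations has divisor $C+H-A$. It equals 1 on $D\setminus\Sigma$, where $\Sigma:=D\cap(C\cup H)=D\cap A$ is finite.

Let $B_0,B_1$ be two further curves on $Y$, whose equations $t_0,t_1$ agree on $D$ and do not vanish on $\Sigma$. Set $g:=t_0/t_1$. Computing the 0-cycle $(C+H-A)\cdot(B_0-B_1)$ in two ways, we get
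\begin{equation}\label{rec}
\dv(g|_C)+\dv(g|_H)-\dv(g|_A)=\dv(\varphi|_{B_0})-\dv(\varphi|_{B_1}).
\end{equation}
Each of these five functions equals 1 wherever its curve meets $D$.

As $k$ is infinite, for $n'\gg0$ there is a section $\tau$ of $\mathcal O(n')|_D$ defined over $k$, with finitely many zeros, none of them in $\Sigma\cup\mathrm{Sing}\,D$. The extensions of $\tau$ to $Y$ form a system $V$ defined over $k$, which we call a {\sl test system}. One test system can serve two given curves $C$. For $x\in U(F)$, the hyperplane $V_x\subset V$ of sections vanishing at $x$ is a system defined over $\overline{k(x)}$, with $Z=D\cup\{x\}$. Distinct points give distinct hyperplanes.

\begin{lemma}\label{free}
Suppose that $m$ is regular along $C\cap U$ for each free curve $C$, and write $\mu_C$ for the extension. Then, for any $x\in U(F)$, the vector $\widetilde m(x):=\mu_C(x)$ is independent of the free curve $C$ through $x$. The function $\widetilde m$ extends $m$.
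\end{lemma}
\begin{proof}
Take $B_0$ general in $V_x$ and $B_1$ general in $V$. Apply to each term of (\ref{rec}) the map $\mu$ of its own curve. The two sides give the same result, namely 0.

Let $y\neq x$ be a point of $B_i\cap(C\cup H\cup A)$. By Lemma~\ref{residual} with $k_1=\overline{k(x)}$, it is generic on each of the curves through it, over a field of definition of that curve. By (\ref{value}), it contributes the same multiple of $m(y)$ to both sides. The point $x$ lies only on $C$ and $B_0$, and it has positive multiplicity. Hence $\mu_C(x)=\mu_{B_0}(x)$. The same $B_0$ can be used for two given free curves, which proves the independence.

Some point of $U^{\gen}$, and so by transitivity every point, is a generic point of a free curve. Therefore $\widetilde m$ extends $m$.
\end{proof}

A {\sl modification} of $Y$ consists of a small field $K$ and a composition $\pi:Y'\to Y_K$ of blow-ups of $K$-points, possibly of none. We set $U':=\pi^{-1}(U_K)$.

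\begin{proposition}\label{surf}
Suppose that, for each modification, $m$ is regular along $C\cap U'$ for all curves $C$ on $Y'$ that are free over $K$. Then $m$ is regular.
\end{proposition}
\begin{proof}
Lemma~\ref{free} gives a function $\widetilde m'$ on $U'(F)$ for each modification. We claim that $\widetilde m'=\widetilde m\pi$. For a base change this is clear, as a curve free over $K$ is free over $k$. For a single blow-up, each point upstairs lies on the strict transform of a free curve: take a general curve through a point, with a prescribed tangent if necessary. This strict transform is free and is isomorphic to the original curve. The claim follows by induction.

We have to show that $\widetilde m$ kills the defining relations of $h_0(U_F)$. By the claim and embedded resolution, it suffices to treat $\dv f$, where $f$ is a function on a smooth curve $C$ on $Y$, the divisor $C+D$ has normal crossings, and $f=1$ on $C\cap D$.

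Choose $H,A,\varphi$ as above, and extend $f$ by 1 to $Z:=C\cup D$. For $n'\gg0$, take a section $\tau_1$ of $\mathcal O(n')|_Z$ that vanishes on the polar divisor of $f$ and has finitely many zeros, none of them in $\Sigma\cup\mathrm{Sing}\,Z$. Then $\tau_0:=f\tau_1$ is a regular section whose zeros are smooth points of $Z$. Let $B_i$ be a general curve whose equation extends $\tau_i$. Then $g|_C=f$, so (\ref{rec}) expresses $\dv f$ through defining relations on the free curves $H,A,B_0,B_1$. These are killed by $\widetilde m$.
\end{proof}

\section{The case of arbitrary dimension}

\subsection{Reduction to surfaces}
Let $k=\overline k$, and $U$ be a smooth irreducible $k$-variety of dimension $d$. A {\sl pointed curve} in $U$ is a $k$-dominant morphism $\nu:C\to U_F$ from a curve, together with a point $c\in C(F)$. Constant maps to generic points are allowed, and we shrink $C$ around $c$ when convenient.

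Two pointed curves are {\sl adjacent} if there are a small field $K$, a smooth irreducible $K$-surface $Y\to U_K$ and a point $y\in Y(F)\setminus Y(K)$, such that both curves factor through $K$-dominant maps to $Y_F$ sending the marked points to $y$.

\begin{lemma}\label{chain}
Let $(C,c)$ be a pointed curve in $U$. Let $u_1,\dots,u_r\in k(U)$ be regular at $\nu(c)$, with values algebraically independent over $k$. Then a chain of adjacent pointed curves joins $(C,c)$ to one on which all $u_i$ are constant.
\end{lemma}
\begin{proof}
Spread out $(C,c,\nu)$. We get a smooth family of curves $T\to S$ over a smooth irreducible $k$-variety of dimension $n\ge1$, a section, and a dominant morphism $T\to U$, such that $(C,c,\nu)$ is the fibre over a point of $S^{\gen}$. Let $p\in T(F)$ be the image of $c$, so $\td(p/k)=n$.

A {\sl frame} is a set of $n$ elements of $k(T)$, regular at $p$, whose values at $p$ are algebraically independent. A {\sl slice} of a frame is a non-constant map from a curve to $T_F$, with a marked point over $p$, on which the frame is constant. Slices exist since $\dim T=n+1$. They are $k$-dominant, since their generic points have transcendence degree $n+1$ over $k$.

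The curve $C$ is a slice of a frame pulled back from $S$, while $u_1,\dots,u_r$ can be completed to a frame. By the exchange property of transcendence bases, it suffices to show that slices of two frames with $n-1$ common members $t_1,\dots,t_{n-1}$ are adjacent.

Set $K_0:=k(t_1(p),\dots,t_{n-1}(p))$ and $K:=\overline{K_0}$. The generic fibre $T_0$ of $(t_1,\dots,t_{n-1})$ is a regular surface over $K_0$. Let $Y$ be the normalization of $(T_0\otimes_{K_0}K)_{\mathrm{red}}$. The map $Y(F)\to T_0(F)$ is bijective, because separable base change preserves normality, and normalization in a purely inseparable extension is a universal homeomorphism. Each slice dominates a component over $K$, so it lifts to $Y$. Both marked points go to the unique preimage $y$ of $p$. As $\td(y/K)=1$, the normal surface $Y$ is smooth at $y$, and $y\notin Y(K)$.
\end{proof}

Any two maps of curves $\nu_i:(C_i,c_i)\to(U_F,x)$, $i=1,2$, factor locally through one smooth surface. Namely, let $\pi:U_0\to\A^d_F$ be \'etale, with $x\in U_0\subseteq U_F$ and $\pi(x)=0$. Shrink the curves so that they map to $U_0$. Let $C_1*C_2$ be the connected component through $(c_1,c_2,x)$ of
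\[\{(a_1,a_2,z)\in C_1\times C_2\times U_0\mid\pi(z)=\pi\nu_1(a_1)+\pi\nu_2(a_2)\}.\]
It is \'etale over $C_1\times C_2$ and maps to $U_F$. The curves lift to it by $a\mapsto(a,c_2,\nu_1a)$ and $a\mapsto(c_1,a,\nu_2a)$.

\begin{proposition}\label{criterion}
Let $k$ be perfect and $W$ be any smooth representation. A generic function $m:U^{\gen}\to W$ that is regular along all $k$-dominant curves is regular.
\end{proposition}
\begin{proof}
We may assume that $k=\overline k$ and $d\ge1$. By Proposition~\ref{surf}, applied over a field of definition, $m$ is regular along each smooth $k$-dominant surface $q:Y\to U_F$. Hence adjacent pointed curves have the same value $\mu_C(c)$.

If $\nu(c)$ is generic, apply Lemma~\ref{chain} to a transcendence basis of $k(U)$. It joins $(C,c)$ to a constant curve, so
\begin{equation}\label{genval}
\mu_C(c)=m(\nu c)\quad\text{whenever }\nu(c)\in U^{\gen}.
\end{equation}
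Applying this to a generic line through a point $y$ of a surface $Y$ as above, we get $\mu_Y(y)=m(qy)$ whenever $qy\in U^{\gen}$. Consequently, $\mu_C$ is the restriction of $\mu_Y$ for every $k$-dominant curve $C$ that factors through $Y$.

The surfaces $C_1*C_2$ now show that $\widetilde m(x):=\mu_C(c)$ is the same for all pointed curves with $\nu(c)=x$. The function $\widetilde m$ extends $m$ by (\ref{genval}), and $\widetilde mq=\mu_Y$ for each $Y$ as above.

Finally, let $\nu_1:C_1\to U_F$ be any map from a curve. Near each point it factors through a $k$-dominant surface $C_1*C_2$, with $C_2$ a generic line. So $\widetilde m\nu_1$ factors through $h_0$ locally on $C_1$, and therefore globally, by Lemma~\ref{moving}(2). Thus $\widetilde m$ factors through $h_0(U_F)$.
\end{proof}

\subsection{Stable representations}

\begin{theorem}\label{main}
Let $k$ be a perfect field. Any generic function on a smooth $k$-variety with values in a stable representation is regular. For any smooth proper irreducible $X$, the natural map $C_{k(X)}\to CH_0(X_F)_{\Q}$ is an isomorphism.
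\end{theorem}
\begin{proof}
A stable representation remains stable on restriction to $G_K$. So the first assertion follows from Propositions~\ref{curves} and~\ref{criterion}.

By Galois descent, a $G_L$-invariant element of $CH_0(X_F)_{\Q}$ comes from a purely transcendental extension of $L$. Such extensions do not change $CH_0$. Hence the invariants are $CH_0(X_L)_{\Q}$, and $CH_0(X_F)_{\Q}$ is stable. This gives the natural map. The tautological generic function $X^{\gen}\to C_{k(X)}$ is regular, and its extension is the inverse map, since $X^{\gen}$ spans both sides.
\end{proof}

Let $\mathrm{Cor}^{\circ}$ be the category of smooth projective irreducible $k$-varieties with $\Hom(Y,X)=CH_0(X_{k(Y)})_{\Q}$, composed as correspondences. Its additive pseudo-abelian envelope is the category of birational Chow motives \cite{KS}.

\begin{corollary}\label{structure}
\begin{enumerate}
\item Sending $W$ to $X\mapsto W^{G_{k(X)}}$ is an equivalence between $\cI_G$ and the category of contravariant linear functors from $\mathrm{Cor}^{\circ}$ to $\Q$-vector spaces.
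\item The operation $\cI(W_1\otimes W_2)$ is associative on $\cI_G$, and
\[\cI(CH_0(X_F)_{\Q}\otimes CH_0(Y_F)_{\Q})=CH_0((X\times Y)_F)_{\Q}.\]
\item Suppose that all numerically trivial self-correspondences of $X\in\mathrm{Cor}^{\circ}$ are nilpotent, as holds for products of curves and abelian varieties \cite{Ki}. Let $W\in\cI_G$ be irreducible with $W^{G_{k(X)}}\neq0$. Then $W$ factors through numerical equivalence, and $\dim W^{G_L}<\infty$ for all finitely generated $L$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Given $L$, a smooth vector has a finite orbit under $G_{L(T)}$ for some finite set $T$ of independent variables. Averaging over this orbit shows that $W^{G_L}$ surjects onto the $G_L$-invariants of any quotient of a stable $W$. So $\cI_G$ is closed under subquotients and sums, and taking invariants is exact on it.

By Theorem~\ref{main}, the objects $CH_0(X_F)_{\Q}$ are thus compact and projective in $\cI_G$, and the morphisms between them are those of $\mathrm{Cor}^{\circ}$. They generate $\cI_G$, since any function field has a finite extension with a smooth projective model \cite{dJ}. The equivalence follows by Morita theory.

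(2) By Lemma~\ref{moving}, $\bigotimes_iCH_0((X_i)_F)_{\Q}$ is spanned by the generic points of $\prod_iX_i$. By Theorem~\ref{main}, its largest stable quotient is $CH_0((\prod_iX_i)_F)_{\Q}$. Hence $\cI(W_1\otimes W_2\otimes W_3)\to\cI(\cI(W_1\otimes W_2)\otimes W_3)$ is an isomorphism on generators. Both sides commute with colimits in each variable.

(3) View $W$ as a simple functor, and choose a surjection $\Hom(-,X)\to W$. Nil ideals annihilate the simple $\mathrm{End}(X)$-module $W(X)$. So the image in $W$ of the numerically trivial correspondences is a subfunctor vanishing at $X$, and therefore zero. Thus $W(Y)$ is a quotient of the finite-dimensional space of correspondences from $Y$ to $X$ modulo numerical equivalence.
\end{proof}

\section{The case of sheaves with transfers}

We extend $\cF\in\HI$ to fields and to smooth varieties over them by direct limits, and use the following standard facts, see \cite{V,MVW,D}.
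\begin{itemize}
\item[(a)] The functor $\cF\mapsto\cF(F)$ is exact and commutes with sums. For $L$ of finite transcendence degree over $k$, one has $\cF(F)^{G_L}=\cF(L)$. (Transfers give Galois descent, so an invariant lies in some $\cF(L(T))$. It equals its copy in new independent variables, which can be specialized.)
\item[(b)] The category $\HI$ is generated by sheaves $\underline h_0(U)$, for smooth $U$, such that $\Hom(\underline h_0(U),\cF)=\cF(U)$ and $\underline h_0(U)(F)=h_0(U_F)$.
\item[(c)] Set $\cF_{-1}:=\underline{\Hom}(\mathbb G_m,\cF)\in\HI$, and write $\rho\cdot u$ for the evaluation. A rational section $\alpha\in\cF(k(U))$ has residues $\partial_P\alpha\in\cF_{-1}(k(P))$ along prime divisors, and it lies in $\cF(U)$ if and only if they all vanish. Under an extension of discrete valuations, the residue is multiplied by the ramification index. If $\rho$ has no pole along $P$, then $\partial_P(\rho\cdot u)=\mathrm{ord}_P(u)\rho|_P$.
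\end{itemize}
A representation is {\sl motivic} if it is isomorphic to some $\cF(F)$. By (a), generic functions with values in $\cF(F)$ are the same as rational sections of $\cF$. In general, call a generic function {\sl rational} if it is regular on a dense open subset.

For a curve $C$, let $J=\coprod_nJ^n$ be the generalized Picard scheme of $\overline C$ with reduced modulus $\overline C\setminus C$. Then $h_0(C_F)=J(F)_{\Q}$. We denote a divisor and its class by the same letter. The generic translations used below go back to Weil's treatment of birational group laws.

\subsection{Morphisms and subquotients}

\begin{proposition}\label{full}
\begin{enumerate}
\item A rational section of $\cF$ on $U$ is regular as a generic function if and only if it belongs to $\cF(U)$.
\item The functor $\HI\to\Sm_G$ is fully faithful, and its essential image is closed under subquotients.
\item A smooth representation is motivic if and only if all generic functions with values in it are rational.
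\end{enumerate}
\end{proposition}
\begin{proof}
(1) Elements of $\cF(U)$ are regular by (b). Suppose that $\alpha$ is regular and has a pole along $P$. Restricting to a $k$-dominant curve through a generic point of $P$, we may assume by (c) that $k=\overline k$, $U=C$ is a curve, and the pole is $p\in C(k)$. The extension $J(F)\to\cF(F)$ of $\alpha$ is given on generic points by a rational section $\beta$ on $J$. For generic $a\in J^0$, one has $\alpha(x)=\beta(a+x)-\beta(a)$ over $\overline{k(a)}$. The right-hand side has no pole at $p$, as $a+p$ is generic. This is a contradiction.

(2) By (1) and (b), $\Hom(\cG,\cF)\to\Hom_G(\cG(F),\cF(F))$ is bijective for $\cG=\underline h_0(U)$. By taking presentations, it is bijective for all $\cG$.

For a subrepresentation $W\subseteq\cF(F)$, let $\cF'(U)\subseteq\cF(U)$ consist of the sections whose values at all points of $U(F)$ lie in $W$. This is a homotopy invariant subsheaf with transfers, and $\cF'(F)\subseteq W$. Any $w\in W$ is the value of some $\alpha\in\cF(U)$ at a generic point. Then $\alpha\in\cF'(U)$ by Lemma~\ref{moving}, so $\cF'(F)=W$. Quotients are motivic by exactness.

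(3) The condition is necessary by (1). If it holds, then $W$ is a quotient of a sum of representations $h_0(U_F)$.
\end{proof}

A rational generic function $m$ on $U$ takes values in a motivic subrepresentation. So it has a polar divisor, and it is regular exactly on the open subsets that miss this divisor. If $(C,c)$ is a pointed curve with $\td(\nu c/k)\ge\dim U-1$, then by (c)
\begin{equation}\label{poles}
\text{$c$ is a pole of $m\nu$}\iff\text{$\nu(c)$ lies on the polar divisor of $m$.}
\end{equation}

\subsection{Extensions}
The next lemma is a form of the acyclicity results of \cite{JR}.

\begin{lemma}\label{lift}
Let $0\to\cF(F)\to W\to W''\to0$ be exact in $\Sm_G$, and $L$ be an infinite field of finite transcendence degree over $k$. Then $W^{G_L}\to(W'')^{G_L}$ is surjective.
\end{lemma}
\begin{proof}
By averaging, an invariant vector lifts to a generic function $w(T)$ on some $\A^n_L$. Then $\kappa(T,T'):=w(T)-w(T')$ is a rational section of $\cF$, and $\kappa(T,T')=\kappa(T,T'')-\kappa(T',T'')$. Specialize $T''$ to a sufficiently general $a\in L^n$. We find that $w(T)-\kappa(T,a)$ takes the same value at any two independent generic points. It is therefore an invariant lift.
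\end{proof}

Fix an extension $0\to\cF(F)\to W\to\cG(F)\to0$ in $\Sm_G$. In the next two lemmas $k=\overline k$, and $m:U^{\gen}\to W$ is a generic function whose image $\overline m$ in $\cG(F)$ is regular on $U$.

\begin{lemma}\label{extcurve}
If $U=C$ is a curve, then $m$ is rational. There are elements $\rho_p\in\cF_{-1}(k)$, $p\in C(k)$, nonzero exactly at the poles of $m$, such that
\[m(\dv f)=\sum_p\rho_p\cdot f(p)\]
whenever $f=1$ on $\overline C\setminus C$ and $\dv f$ is supported on $C^{\gen}$.
\end{lemma}
\begin{proof}
The function $\overline m$ extends to $J(F)$. By Lemma~\ref{lift}, this extension lifts to a generic function $\varepsilon$ on each $J^n$ with values in $W$. Then
\[\psi(a,x):=m(x)+\varepsilon(a)-\varepsilon(a+x),\qquad\kappa(a,b):=\varepsilon(a+b)-\varepsilon(a)-\varepsilon(b)\]
are rational sections of $\cF$ on $J\times C$ and on $J\times J$. One has
\[\psi(a,x)-\psi(a',x)=\kappa(a+x,a'-a)-\kappa(a,a'-a),\]
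and the right-hand side has no pole along $x=p$ for $p\in C(k)$. So the finite set $P$ of points $p$ such that $\psi$ has a pole along $J^n\times\{p\}$ is independent of $n$. Thus $\psi$ has no pole at $(a,x)$ if $x\notin P$ and $a$ is generic over $k(x)$.

We claim that $m$ is regular on $C\setminus P$. Let $f$ be non-constant, equal to 1 on $(\overline C\setminus C)\cup P$, with divisor supported on $C^{\gen}$. The fibres $Z_{\lambda}$ of $f$, for $\lambda\in\mathbb P^1\setminus\{1\}\cong\A^1$, lie in $C\setminus P$ and have the same class in $J$. Over a small field of definition $K$, choose a finite cover $\lambda:\Gamma\to\mathbb P^1\setminus\{1\}$ by a curve, and morphisms $x_i:\Gamma\to C\setminus P$ with $Z_{\lambda(b)}=\sum_ix_i(b)$. For $a\in J^0$ generic over $K$, set
\[\Psi(b):=\sum_i\psi\bigl(a+x_1(b)+\dots+x_{i-1}(b),\,x_i(b)\bigr).\]
This rational section of $\cF$ has no poles in $\Gamma(K)$. At a generic point $b$, and at points $b_0,b_{\infty}$ over $0,\infty$, all arguments of $\psi$ are generic over $k$. At these points
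\[\Psi(b)=m(Z_{\lambda(b)})+\varepsilon(a)-\varepsilon(a+Z_0).\]
Hence $\Psi-\Psi(b_0)$ is the pull-back of the rational section $m(Z_{\lambda})-m(Z_0)$ of $\cF$ on $\A^1_K$. The latter could have poles only at $K$-points, so it has none, and it is constant by homotopy invariance. Therefore $\Psi(b_{\infty})=\Psi(b_0)$, i.e., $m(\dv f)=0$. The claim follows from Lemma~\ref{moving}.

Now let $P$ be the set of poles of $m$. Consider the map $(F^{\times})^P\to h_0((C\setminus P)_F)$ that sends $(f(p))_{p\in P}$ to $\dv f$, where $f=1$ on $\overline C\setminus C$. Its composition with the extension of $m$ lands in $\cF(F)$. By Proposition~\ref{full}, its components are elements $\rho_p\in\Hom(\mathbb G_m,\cF)=\cF_{-1}(k)$. The quotient of $h_0((C\setminus P)_F)$ by the span of the $p$-th factor is $h_0$ of the curve with $p$ put back. So $\rho_p\neq0$ for $p\in P$.
\end{proof}

\begin{lemma}\label{extsurf}
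If $U$ is a surface, then $m$ is rational.
\end{lemma}
\begin{proof}
Write $U=Y\setminus D$ as in \S\ref{surfaces}. By a pole on a curve we mean a pole of the restriction of $m$, lying in $U$. Let $C$ be a free curve and $x\in C\cap U$. Choose $H,A,\varphi$ and a test system $V$ as in \S\ref{recipr}, and a small field $K$ over which all of these are defined.

For $t\in V^{\gen}$, the poles on $B_t$ are algebraic over $k(t)$. So there are a smooth $k$-variety $V'$, finite over a dense open subset of $V$, morphisms $q_j:V'\to U$ and sections $\rho_j\in\cF_{-1}(V')$ with the following property: at any point over $t\in V^{\gen}$, their values are the distinct poles on $B_t$ and the corresponding nonzero elements of Lemma~\ref{extcurve}.

For $t$ generic over $K$, set $\alpha(t):=m((C+H-A)\cdot B_t)$. By Lemma~\ref{residual}, we can apply Lemma~\ref{extcurve} on $B_t$. This gives
\begin{equation}\label{alpha}
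\alpha=\sum_j\rho_j\cdot\varphi(q_j).
\end{equation}
In particular, $\alpha$ is a rational section of $\cF$ on $V_K$. Applying Lemma~\ref{extcurve} on $C,H,A$ instead, we get $\alpha(t)-\alpha(t')=\sum_p\pm\rho_p\cdot(t(p)/t'(p))$ for independent $t,t'$, where $p$ runs over the poles on these three curves. Therefore
\begin{equation}\label{hyper}
\text{$x$ is a pole on $C$}\iff\text{$\alpha$ has a pole along $V_x$.}
\end{equation}

Suppose that $x\notin U(k)$, and let $t\in V_x$ be generic over $K$. As $V_x$ is not defined over $k$, one has $t\in V^{\gen}$. So we can compute the residue of $\alpha$ from (\ref{alpha}), at a point of $V'$ over $t$. By Lemma~\ref{residual}, no point of $B_t\cap(C\cup H\cup A)$ other than $x$ is algebraic over $k(t)$. Hence $\varphi(q_j)$ is a unit there unless $q_j=x$, in which case it vanishes. Thus $x$ is a pole on $C$ if and only if it is a pole on $B_t$. This property of $x\in U(F)\setminus U(k)$ is therefore independent of the free curve $C$. Call such points {\sl polar}.

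Fix one test system $V$. A polar point $x$ is a pole on the general curve $B_t$ of $V_x$, as that curve is free. So $x$ is a generic point of the image of some $q_j$, and it is algebraic over $k(t)$. Since $\td(t/k(x))=\dim V-1$, we get $\td(x/k)=1$. Hence all polar points lie on a divisor defined over $k$. Add this divisor to $D$.

Now there are no polar points. The generic curve of any test system is free and has no $k$-points in $U$, so it has no poles. Then $\alpha=0$ by (\ref{alpha}), and by (\ref{hyper}) no free curve has any poles, even at $k$-points.

This property persists under base change. After a blow-up, each point lies on the strict transform of a free curve, so again there are no polar points, and the previous paragraph applies. Thus the hypothesis of Proposition~\ref{surf} holds.
\end{proof}

\begin{theorem}\label{serre}
Let $k$ be a perfect field. The functor $\cF\mapsto\cF(F)$ is an equivalence of $\HI$ with a full subcategory of $\Sm_G$ closed under sums, subquotients and extensions. The subcategory $\cI_G$ corresponds to the birational sheaves, i.e., those with $\cF(U)=\cF(k(U))$ for all smooth irreducible $U$.
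\end{theorem}
\begin{proof}
By Theorem~\ref{main} and Proposition~\ref{full}, any stable representation comes from a birational sheaf. Conversely, a birational sheaf does not change under purely transcendental extensions. So $\cF(F)^{G_L}=\cF(L)$ for all $L$ by Galois descent, and $\cF(F)$ is stable.

It remains to show that any generic function $m:U^{\gen}\to W$ is rational, where $W$ is an extension as above. We may assume that $k=\overline k$ and $d=\dim U\ge1$. Shrink $U$ so that $\overline m$ is regular and there is an \'etale map $u=(u_1,\dots,u_d):U\to\A^d$. By Lemma~\ref{extcurve}, $m$ has finitely many poles on the geometric generic fibre of each of the $d$ coordinate projections $U\to\A^{d-1}$. These points have transcendence degree $d-1$ over $k$. Remove their closures from $U$.

By Lemma~\ref{extsurf}, $m$ is rational along each $k$-dominant surface. By (\ref{poles}), the marked points of two adjacent pointed curves are then either both poles, or both regular points with the same value. Apply Lemma~\ref{chain} to $d-1$ of the coordinates, and to all $d$ of them. For a pointed curve $(C,c)$ we get:
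\begin{itemize}
\item[(i)] if $\td(\nu c/k)\ge d-1$, then $c$ is not a pole;
\item[(ii)] if $\nu(c)$ is generic, then the value at $c$ is $m(\nu c)$.
\end{itemize}

Let $(C,c)$ now be an arbitrary pointed curve, defined over a small field $K$. Using the coordinates $u-u(\nu c)$, form $q:Y=C*C_2\to U_F$, where $C_2$ is the generic line with direction $v$. A point $y\in Y$ determines $a\in C$ and $\lambda\in\A^1$ with $u(qy)=u(\nu a)+\lambda v$.

Let $y$ be a generic point of a prime divisor of $Y$ over $\overline{K(v)}$, so that $\td(a,\lambda,v/K)=d+1$. If $\lambda=0$, then $a$ is generic on $C$, and $qy$ is generic. Otherwise $v$ is defined over $K(a,\lambda,qy)$, so $\td(qy/K)\ge d-1$. In both cases, (i) applies to a generic line in $Y$ through $y$, and by (\ref{poles}) the divisor is not polar. Hence $m$ is regular along $Y$.

By (ii), $\mu_Y(y)=m(qy)$ whenever $qy$ is generic. So the restriction of $\mu_Y$ to $C$ extends $m\nu$ near $c$. Thus $m$ has no poles along $k$-dominant curves, and it is regular by Proposition~\ref{criterion}.
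\end{proof}

Since $\HI$ is the heart of a $t$-structure, and $\cF\mapsto\cF(k)$ is exact, we obtain:

\begin{corollary}
For $\cF,\cG\in\HI$ and $i\le1$,
\[\Ext^i_{\Sm_G}(\cG(F),\cF(F))=\Hom_{DM^{\mathrm{eff}}(k,\Q)}(\cG,\cF[i]).\]
The subrepresentations of $\cF(F)$ correspond bijectively to the subobjects of $\cF$ in $\HI$. The trivial representation is projective among the motivic ones.
\end{corollary}

\section{Some remarks on higher extensions}\label{higher}

The representation $CH_0(X_F)_{\Q}$ is projective in $\cI_G$. So the following result disproves the conjecture of \cite{JR} that $\Ext^*_{\cI_G}=\Ext^*_{\Sm_G}$ on $\cI_G$.

\begin{theorem}
Let $k=\mathbb C$. There are a smooth projective surface $X$ and a stable representation $W$ such that $\Ext^2_{\Sm_G}(CH_0(X_F)_{\Q},W)\neq0$.
\end{theorem}
\begin{proof}
For a surface $X$, let $N$ be the quotient of $\bigoplus_C(F(C)^{\times}/F^{\times})_{\Q}$ by the tame symbols. Here $C$ runs over all integral closed curves in $X_F$, possibly singular. The divisor map sends $N$ onto the module $R$ of 0-cycles rationally equivalent to zero. Its kernel is the group of indecomposable classes
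\[W:=\bigl(CH^2(X_F,1)/\Pic(X_F)\cdot F^{\times}\bigr)_{\Q}.\]

This representation is stable. Indeed, let $W_L$ be the image of $CH^2(X_L,1)_{\Q}$. By the localization sequence, $CH^2(X_{L(t)},1)$ is generated by $CH^2(X_L,1)$ and by norms of classes $\mathcal L\cdot(t-a)$, with $a$ algebraic over $L$ and $\mathcal L\in\Pic(X_{L(a)})$. So $W_{L(t)}=W_L$, and averaging gives $W^{G_L}=W_L$.

There are complex surfaces carrying a non-torsion indecomposable class \cite{MS,CL}. By specialization, such a class remains nonzero in $W$. We may assume that it is represented by $z=\sum_i(C_i,f_i)$ with smooth $C_i$. To arrange this, blow up until the curves are smooth, and complete the lifted chain to a cycle by functions on the exceptional rational curves. The new class pushes forward to the old one, so it is still indecomposable.

Suppose that the group $\Ext^2$ vanishes. By Lemma~\ref{lift}, $\Ext^1(\Q[X(F)],W)=0$. Hence $\Ext^1(R,W)=0$, and there is an equivariant retraction $\theta:N\to W$.

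Let $C$ be a smooth curve on $X$ defined over a small field $K$. Then $\theta$ gives a $G_K$-map from the principal divisors on $C$ to $W$. It extends to all divisors, because $\Pic(C)_{\Q}$ is projective in $\cI_{G_K}$, and this category is closed under extensions \cite{R1}. By Proposition~\ref{curves}, we can subtract a map factoring through $\Pic(C)$ so that the extension vanishes at the generic points. Denote the result by $\delta_C$. By Lemma~\ref{moving}, it does not depend on $K$.

The proof of Lemma~\ref{free} now applies with $D=\emptyset$, $m=0$ and $\delta_C$ in place of $\mu_C$. It used only (\ref{value}) and the equality of the results on the two sides of (\ref{rec}). That equality holds here because $\theta$ kills the tame symbol of $\{\varphi,g\}$. So there is a function $\delta$ on $X(F)$ with $\theta(C,f)=\delta(\dv f)$ for all free curves $C$.

The last step in the proof of Proposition~\ref{surf} shows that each $(C_i,f_i)$ is, modulo a tame symbol, a combination of functions on free curves. Therefore $z=\theta(z)=\delta(\dv z)=0$, a contradiction.
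\end{proof}

\end{document}
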